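\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\calo{{\mathcal O}}
\newcommand\calf{{\mathcal F}}
\newcommand\fa{{\mathfrak a}}
\newcommand\eps{\varepsilon}
\newcommand\llog{\log_2\log_2}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Moving curves and maximal Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a big and nef line bundle on a smooth complex projective
surface. We show that the Seshadri constant of $L$ at
$r\geq 600+21\llog(2L^2)$ very general points equals $\sqrt{L^2/r}$,
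unless the surface is fibered by curves of degree less than
$4\sqrt{L^2/r}$. The threshold in the Nagata--Biran--Szemberg
conjecture, by contrast, is at least $L^2$. The proof iterates the
Ein--Lazarsfeld inequality for moving curves at infinitely near
points of rapidly decreasing weights.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth complex projective surface. By a \emph{family of
type $(r,m)$} we mean an irreducible family of reduced and irreducible
curves $C\subset S$, each with $r$ marked points of multiplicity at
least $m\geq1$, such that the marked points fill a dense subset of
$S^r$.

For such a family the inequality of Ein and Lazarsfeld \cite{el},
applied after blowing up $r-1$ of the points, gives
$$C^2\geq rm^2-m.$$
For $m\geq2$, Xu \cite[Lemma 1]{xu} adds $1$ to the right hand side,
and Knutsen, Syzdek and Szemberg \cite[Theorem A]{kss} add the gonality
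of the normalization of $C$. The term $-m$ separates these bounds from
statements of Nagata type. We remove it as soon as $r$ is of the order
of $\log\log m$.

\begin{thmA}
Let $C$ be a member of a family of type $(r,m)$ on $S$, where
$r\geq 600+21\llog(2m)$. Then either
$$C^2\geq rm^2,$$
or $S$ is fibered by curves $F$ with $C\cdot F<4m$.
\end{thmA}

Here \emph{fibered by curves $F$} means that $F$ is the general fiber of
a morphism with connected fibers from $S$ onto a curve. This
alternative cannot be omitted, see Example \ref{exa:scroll}.

Theorem A comes from a result on Seshadri constants. For a big and nef
line bundle $L$, let $\eps(L;r)$ be its Seshadri constant at $r$ very
general points. It is at most $\sqrt{L^2/r}$, and is called
\emph{maximal} if equality holds. Our main result is the following.

\begin{thmB}
Let $L$ be a big and nef line bundle on $S$ and let
\begin{equation}\label{eq:threshold}
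r\geq 600+21\llog(2L^2).
\end{equation}
Then either
$$\eps(L;r)=\sqrt{L^2/r},$$
or $S$ is fibered by curves $F$ with $L\cdot F<4\sqrt{L^2/r}$.
\end{thmB}

For instance, $r=1000$ satisfies \eqref{eq:threshold} whenever
$L^2\leq10^{150000}$. No other invariant of $S$ or $L$ enters, in
particular neither the Picard number nor a very ample multiple of $L$.

Two lines of earlier work meet here. The first derives a fibration from
a Seshadri constant which misses the maximum by a definite factor, as
in \cite{nak} and \cite[Theorem B]{kss}. For $r\geq2$ points, Syzdek and
Szemberg \cite[Theorem 4.1]{ss} obtain a fibration by Seshadri curves if
$\eps(L;r)<\sqrt{1-1/r}\cdot\sqrt{L^2/r}$. In Theorem B any failure of
maximality forces a fibration, although the fibers need not compute
the constant.

The second is the Nagata--Biran--Szemberg conjecture
\cite[Conjecture 2.1]{stsz}, which predicts maximality for
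$r\geq k^2L^2$ if $|kL|$ contains a smooth curve of positive genus.
OpenAI recently proved Nagata's conjecture \cite{oai1}, and maximality
on every polarized surface for $r$ sufficiently large \cite{oai2}.
Explicit thresholds are given in \cite{bru,ito,lu}: one may take
$k^2L^2$ if $|kL|$ contains a suitable nodal curve, and $4k^2L^2$ if $kL$
is very ample and $S\neq\PP^2$. All these thresholds are at least $L^2$.
Theorem B shows that only fibrations of small degree can make so many
points necessary.

In the proof the $r$ points collide in groups of about $21$. Each group
becomes a scheme with two branches, and its length can be divided
between the branches almost arbitrarily (Section \ref{sec:coll}). This
produces infinitely near points which have very small weights but are
still free to move. At such a point the Ein--Lazarsfeld inequality
loses only the square of the weight, so each group squares the relative
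error left by the preceding one. After about $\log\log L^2$ steps the
integrality of intersection numbers removes the error altogether
(Section \ref{sec:moving}). One further ingredient, Lemma
\ref{lemma:plane}, is due to OpenAI.

We do not know whether the right hand side of \eqref{eq:threshold} can
be replaced by an absolute constant. Proposition \ref{prop:uniform}
shows that this is true up to an error which is doubly exponentially
small in $r$. The numerical constants have not been optimized.

\section{Self-intersection of moving curves and nef divisors}
\label{sec:moving}

The aim of this section is Proposition \ref{prop:nef}, which constructs
nef divisors on blow-ups of $S$ without any loss of volume. Pull-backs
of divisors are denoted by the same letter.

We call a reduced and irreducible curve $C$ on a smooth projective
surface $Y$ \emph{moving} if $\Hilb(Y)$ has positive dimension at $C$.
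Then $C^2\geq0$, and if $C^2=0$, the general deformation of $C$ is the
general fiber of a fibration of $Y$. For a nef $\mathbb Q$-divisor $M$ put
$$\varphi(M)=\inf\{M\cdot C\;|\;C\subset Y\text{ moving}\}.$$

Let $B\subset Y$ be a smooth irreducible curve, let $q\in B$, and let
$b\geq u\geq1$ be integers. Choose local coordinates at $q$ with
$B=\{y=0\}$. The ideal $(x^b,y^u)$ is resolved, following the Euclidean
algorithm, by blowing up a chain of infinitely near points
$q_1=q,q_2,\dots,q_n$. On the resulting surface $Y'$ it generates
$\calo_{Y'}(-D)$, where
$$D=\sum\mu_iE_i,\qquad u=\mu_1\geq\dots\geq\mu_n>0,\qquad
\sum\mu_i^2=bu,$$
and $E_i$ is the total transform of the $i$-th exceptional curve. The
divisor $-D$ has nonnegative degree on all exceptional curves, and
degree $-b$ on the strict transform of $B$. For $i\geq2$ the point $q_i$
is an intersection point of two components of the total transform of
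$B$. Hence $Y'$ and $D$ do not depend on the coordinates.

We call these data the \emph{block of base $b$ and height $u$} along $B$
at $q$, and $bu$ its \emph{volume}. If $b=u$, the block is the single
point $q$ with weight $u$.

The first lemma adapts the argument of \cite{el} to blocks. Although
all $n$ points move, only the first multiplicity is lost.

\begin{lemma}\label{lemma:el}
Let $q\in B$ be very general. Let $C\neq B$ be an irreducible curve
through $q$ whose strict transforms have multiplicities $c_i$ at the
points $q_i$. Then $C$ is moving and
$$C^2\geq\sum c_i^2-c_1.$$
\end{lemma}

\begin{proof}
The pairs $(C,q)$ with $C\neq B$ and $q\in C\cap B$ form countably many
irreducible families on which the $c_i$ are constant. As $q$ is very
general, our pair lies in a family dominating $B$. Since $C\cap B$ is
finite, the curves in this family vary. Thus $C$ is moving.

To prove the inequality we may replace $(C,q)$ by a general member of
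the family. We can then find a holomorphic one-parameter subfamily
$(C_\tau,q_\tau)$ with $C_0=C$ and $q_\tau=(\tau,0)$ in local
coordinates as above, whose Kodaira--Spencer class
$\rho\in H^0(C,\calo_C(C))$ at $\tau=0$ is nonzero. If $f(x,y,\tau)$ is a
local equation of $C_\tau$, then $\rho$ is represented near $q$ by
$\partial_\tau f$. Here and below derivatives are evaluated at
$\tau=0$.

Put $\Gamma=\sum c_iE_i$. For every $\tau$ the pull-back of
$f(x+\tau,y,\tau)$ to $Y'$ is a local section of $\calo(-\Gamma)$. The
same is therefore true of $\partial_xf+\partial_\tau f$.

A vector field which is tangent to $B$ and vanishes at $q$ lifts to the
blow-up of $q$. The lift is tangent to all components of the total
transform of $B$, so it vanishes at their intersection points. By
induction it lifts to $Y'$ and is tangent to all exceptional curves.
This applies to $x\partial_x$ and $y\partial_x$, so $x\partial_xf$ and
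$y\partial_xf$ are sections of $\calo(-\Gamma)$. As $x$ and $y$ generate
$\calo(-E_1)$, we see that $\partial_xf$ is a section of
$\calo(E_1-\Gamma)$. Hence so is $\partial_\tau f$.

Thus $\rho$ induces a nonzero section of $\calo_{C'}(C'+E_1)$ on the
strict transform $C'=C-\Gamma$. The degree of this line bundle is
$C^2-\sum c_i^2+c_1$.
\end{proof}

Estimates of the following kind are familiar for distinct points, see
\cite{ss} for (a) and \cite{el,ku} for (b).

\begin{lemma}\label{lemma:step}
Let $M$ be a nef $\mathbb Q$-divisor on $Y$ with $M\cdot B\geq b$, and
let $q\in B$ be very general.
\begin{itemize}
\item[(a)] If $\varphi(M)\geq u$ and $M^2\geq bu+3u^2$, then $M-D$ is nef
and $\varphi(M-D)\geq u$.
\item[(b)] If $M$ is integral, $u=1$ and $M^2\geq b$, then $M-D$ is nef.
\end{itemize}
\end{lemma}

\begin{proof}
The divisor $M-D$ has nonnegative degree on the exceptional curves, on
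the strict transform of $B$, and on curves not passing through $q$. For
nefness it remains to take $C$ as in Lemma \ref{lemma:el} and to show
$$M\cdot C\geq z:=\sum\mu_ic_i.$$
We use the index theorem in the form $(M\cdot C)^2\geq M^2C^2$.

(a) If $c_1\geq2$, then $C^2\geq\frac12c_1^2+\sum_{i\geq2}c_i^2$. The
Cauchy--Schwarz inequality gives
$$z^2\leq\Big(2u^2+\sum_{i\geq2}\mu_i^2\Big)C^2=(bu+u^2)\,C^2
\leq(M\cdot C)^2.$$
If $c_1=1$, then $c_1=\dots=c_j=1$ for some $j$, and the other $c_i$
vanish. For $j=1$ we have $M\cdot C\geq\varphi(M)\geq u=z$. For $j\geq2$
we have $C^2\geq j-1$ and
$$z^2\leq j\sum_{i\leq j}\mu_i^2\leq(j-1)bu+ju^2
\leq(j-1)(bu+2u^2)\leq(M\cdot C)^2.$$
So $M-D$ is nef.

Now let $C'$ be any moving curve on $Y'$. Let $C$ be its image, define
$c_i$ and $z$ as before, and put $\sigma=\sum c_i^2$. If $\sigma=0$, then
$C$ is moving and $(M-D)\cdot C'=M\cdot C\geq u$. Suppose $\sigma\geq1$.
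We have $C^2\geq\sigma$ because $C'^2\geq0$. Moreover
$z^2\leq bu\sigma$ and $z\leq u\sigma$. Hence
$$(M\cdot C)^2\geq(bu+3u^2)\sigma\geq z^2+2uz+u^2,$$
that is, $(M-D)\cdot C'\geq u$.

(b) Here $n=b$ and all $\mu_i$ equal $1$. Suppose $M\cdot C<z$. Since
$C^2\geq0$ and $M^2>0$, we have $M\cdot C>0$. By integrality
$1\leq M\cdot C\leq z-1$, and therefore
\begin{equation}\label{eq:int}
(z-1)^2\geq b\Big(\sum c_i^2-c_1\Big).
\end{equation}
If $c_1\geq2$, this contradicts
$$\sum c_i^2-c_1>(c_1-1)^2+\sum_{i\geq2}c_i^2\geq\frac{(z-1)^2}{b}.$$
If $c_1=1$, then $z\leq b$ and $\sum c_i^2-c_1=z-1>0$. So
\eqref{eq:int} gives $z-1\geq b$, again a contradiction.
\end{proof}

We now assemble blocks. For positive integers $\alpha,\beta,\gamma$
with $\alpha,\gamma\geq2\beta$ consider the ideal
$$\fa(\alpha,\beta,\gamma)=(x^\alpha,\,x^\beta y^\beta,\,y^\gamma).$$
It has multiplicity $2\beta$ at the origin. On the blow-up, in the chart
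$y=xy_1$, its transform is $(x^{\alpha-2\beta},y_1^\beta)$, and the other
chart is symmetric. For $e\geq\beta$ the ideal $(x^e,y_1^\beta)$ has
multiplicity $\beta$, and its transform in the chart $y_1=xy_2$ is
$(x^{e-\beta},y_2^\beta)$. So the resolution of
$\fa(\alpha,\beta,\gamma)$ consists of the following blocks.
\begin{itemize}
\item The \emph{center}, of base and height $2\beta$.
\item A chain on the $x$-axis. Write $\alpha-2\beta=k\beta+u$ with
$0\leq u<\beta$. The chain has $k$ blocks of height $\beta$, followed by
one of height $u$ if $u>0$. Each has base $\beta$ and lies along the
exceptional curve of its predecessor, the first one along that of the
center.
\item A chain on the $y$-axis, obtained in the same way from
$\gamma-2\beta$.
\end{itemize}
The total volume is $\beta(\alpha+\gamma)$. All exceptional curves
correspond to monomial valuations in $x,y$.

\begin{prop}\label{prop:nef}
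Let $\beta$ be a positive multiple of $12$, let $s\geq21+\llog\beta$,
and let $a_1,\dots,a_s\geq5\beta$ be integers. Let $L$ be a nef
$\mathbb Q$-divisor on $S$ with $\varphi(L)\geq2\beta$. Assume that
\begin{itemize}
\item[(i)] $L$ is integral and $L^2\geq\beta\sum a_i$, or
\item[(ii)] $L^2\geq\beta\sum a_i+3$.
\end{itemize}
Then there are decompositions $a_i=\alpha_i+\gamma_i$ into integers
$\alpha_i,\gamma_i\geq2\beta$, and distinct points $p_1,\dots,p_s\in S$
with local coordinates, with the following property. If $Y\to S$ is the
resolution of the ideals $\fa(\alpha_i,\beta,\gamma_i)$ at the $p_i$,
and these generate $\calo_Y(-D_i)$, then $L-\sum D_i$ is nef.
\end{prop}

\begin{proof}
Define integers $u_1\geq\dots\geq u_s\geq1$ as follows. The first nine
equal $\beta$, the next eight equal $\beta/3$, the next four equal
$\beta/12$, and
$$u_{i+1}=\lceil3u_i^2/\beta\rceil\quad\text{for }i\geq21.$$
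Then $u_s=1$. Otherwise $6u_{i+1}/\beta\leq(6u_i/\beta)^2$ for
$21\leq i<s$, which gives the absurd inequality
$6u_s/\beta\leq2^{-2^{s-21}}\leq1/\beta$.

We claim that
\begin{equation}\label{eq:reserve}
\beta\sum_{u_i<v}u_i\geq3v^2\qquad\text{for }1<v\leq2\beta.
\end{equation}
For $v$ in the intervals $(\beta,2\beta]$, $(\beta/3,\beta]$ and
$(\beta/12,\beta/3]$ the sum is at least $12\beta$, $3\beta$ and
$\beta/3$ respectively, which suffices. For $1<v\leq\beta/12$ there is
an $i\geq21$ with $u_{i+1}<v\leq u_i$, and
$\beta u_{i+1}\geq3u_i^2\geq3v^2$.

Set $\alpha_i=2\beta+u_i$ and $\gamma_i=a_i-\alpha_i\geq2\beta$. The
first chain of the $i$-th ideal is then a single block of height $u_i$
and volume $\beta u_i$. List the blocks of all $s$ ideals by
nonincreasing height, keeping the natural order within each chain.
Starting with $L$, we subtract them one at a time. A center is placed
at a very general point of a smooth very ample curve $B$. Any other
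block is placed at a very general point of the exceptional curve $B$ of
its predecessor.

Let $M$ be the divisor obtained so far, and let the next block have
base $b$ and height $v$. By induction $M$ is nef and
$\varphi(M)\geq v$. We have $M\cdot B\geq b$. Indeed, for a center this
follows from $\varphi(M)\geq2\beta$. The exceptional curve of a center
starts with degree $2\beta$ and carries at most two blocks of base
$\beta$, while that of a block of height $\beta$ starts with degree
$\beta$ and carries at most one.

If $v>1$, all blocks of height less than $v$ are still to be subtracted.
So \eqref{eq:reserve} gives $M^2\geq bv+3v^2$, and Lemma
\ref{lemma:step}(a) continues the induction. The same holds for $v=1$ in
case (ii). In case (i) the blocks of height $1$, which come last, are
handled by Lemma \ref{lemma:step}(b), where no bound on $\varphi$ is
needed. The final divisor is therefore nef.

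Each point chosen in a chain lies on only one exceptional curve, and
the two chains over a center $p_i$ start at different points. So they
lie on the strict transforms of two smooth transversal germs at $p_i$.
With these germs as coordinate axes, the blocks over $p_i$ are those of
$\fa(\alpha_i,\beta,\gamma_i)$.
\end{proof}

\section{Collisions of fat points}\label{sec:coll}

We next relate the ideals $\fa(\alpha,\beta,\gamma)$ to ordinary
multiple points. For earlier uses of collisions and of satellite points
in interpolation problems see \cite{cm,ev,roe}.

Let $\calf(K,m)\subset\Hilb(\CC^2)$ be the closure of the set of unions
of $K$ distinct fat points of multiplicity $m$. We use two operations
which preserve it. The first is to transport a scheme by a
biholomorphic map defined near its support. The second is to give $x,y$
positive rational weights and to replace an ideal $I\subset\CC[x,y]$ by
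the ideal spanned by the forms of highest weight of its elements. This
is the flat limit obtained by contracting $\CC^2$ to the origin with
these weights \cite[Theorem 15.17]{eis}.

The following lemma is the planar step in the work of OpenAI
\cite{oai2,oai3}, cf.\ \cite[Proposition 8.1]{ito}. We include a proof,
along the same lines, of the form we need.

\begin{lemma}\label{lemma:plane}
Give $x$ degree $1$ and $y$ degree $t$, where $t\geq3/2$. Let $K\geq4t$
and $m\geq1$ be integers. Then there are $K$ distinct points of $\CC^2$
such that every nonzero polynomial with multiplicity at least $m$ at all
of them has degree at least $m\sqrt{Kt}$.
\end{lemma}

\begin{proof}
Call a finite dimensional space of holomorphic functions on a domain
\emph{special} if for any $K$ distinct points it has a nonzero element
of multiplicity at least $m$ at each of them. By semicontinuity of rank,
if bases of special spaces converge locally uniformly to linearly
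independent functions, then these span a special space. Suppose that
the space $W$ of polynomials of degree at most $d>0$ is special. It is
enough to prove $m\leq h$, where $h=d/\sqrt{Kt}$.

Put $\kappa=\sqrt{K/t}\geq2$ and write
$$\kappa=\frac p{2t}+2\theta\qquad\text{with }p\in\mathbb Z,\quad
0<\theta\leq\frac1{4t}.$$
The nodal cubic $g=y^2-x^2(1+x)$ has degree $2t$. Choose local
coordinates $\xi,\zeta$ at the origin with $g=\xi\zeta$, and let $v$ be
the monomial valuation with $v(\xi)=\theta$ and $v(\zeta)=1-\theta$.

Write a nonzero $f\in W$ as $g^\sigma f_1$ with $g\nmid f_1$. On the
normalization $(x,y)=(\lambda^2-1,\lambda^3-\lambda)$ of the cubic,
$f_1$ is a nonzero polynomial in $\lambda$ of degree at most
$2(d-2t\sigma)$. Its orders on the two branches of the node are at least
$v(f_1)/\theta$ and $v(f_1)/(1-\theta)$. Hence
$$v(f)\leq\sigma+2\theta(1-\theta)(d-2t\sigma).$$
The right hand side increases with $\sigma$. If $\xi^i\zeta^j$ occurs in
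the lowest form of $f$, then $\sigma\leq l:=\min(i,j)$, so we may replace
$\sigma$ by $l$. With $k=i-j$ this says that $(k,l)$ lies in the triangle
$$T=\{l\geq0,\ -2\theta(d-2tl)\leq k\leq2(1-\theta)(d-2tl)\}.$$

Take a basis of $W$ with linearly independent lowest forms, substitute
$(\tau^\theta\xi,\tau^{1-\theta}\zeta)$, rescale, and let $\tau\to0^+$.
We find that the monomials $\xi^i\zeta^j$ with $(k,l)\in T$ span a
special space on $(\CC^*)^2$. In the coordinates $\xi$ and $z=\xi\zeta$
this space has the basis $\xi^kz^{\max(0,-k)}(z-1)^l$ with
$(k,l)\in T\cap\mathbb Z^2$. Substitute $z=1+\tau\xi^p\eta$, rescale, and
let $\tau\to0$ again. Then the monomials $\xi^{k+pl}\eta^l$ span a
special space on $(\CC^*)^2$. Their exponents lie in the triangle $T'$
with vertices
$$(-2\theta d,\,0),\qquad((2-2\theta)d,\,0),\qquad
((\kappa-2\theta)d,\,d/(2t)).$$

This triangle has area $d^2/(2t)$ and horizontal width $\kappa d=Kh$. So
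its longest vertical chord has length $h$. For $0\leq\sigma\leq h$, the
vertical chords of length at least $\sigma$ lie over an interval of
length $K(h-\sigma)$.

Choose $K$ points on the line $\eta=1$ and a nonzero
$f=\sum_k\xi^kf_k(\eta)$, with exponents in $T'$, of multiplicity at
least $m$ at each of them. Let $(\eta-1)^\sigma$ be the largest power of
$\eta-1$ dividing $f$. If $f_k\neq0$, the chord over $k$ has length at
least $\sigma$. So the restriction of $f/(\eta-1)^\sigma$ to the line is
a nonzero Laurent polynomial with at most $K(h-\sigma)$ zeros in
$\CC^*$, counted with multiplicity. It has at least $K(m-\sigma)$ such
zeros, whence $m\leq h$.
\end{proof}

In the next statement $K$ and $w$ depend on $\alpha$ and $\gamma$ only
through their sum. This is what allows the free choice of the
decompositions in Proposition \ref{prop:nef}.

\begin{prop}\label{prop:coll}
Let $\alpha,\gamma\geq2\beta$ and $K\geq4(\alpha+\gamma)/\beta$ be
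positive integers, and put $w=\sqrt{\beta(\alpha+\gamma)/K}$. Let $m,n$
be positive integers with $m\geq nw$. Then there is a scheme
$Z\in\calf(K,m)$, supported at the origin, such that
$$v(I_Z)\geq n\cdot v(\fa(\alpha,\beta,\gamma))$$
for every monomial valuation $v$ centered at the origin.
\end{prop}

\begin{proof}
Put $a=\alpha+\gamma$ and $t=a/\beta\geq4$. Then
$m\sqrt{Kt}\geq nw\sqrt{Kt}=na$. Take the fat points given by Lemma
\ref{lemma:plane} and pass to highest forms for the weights $(1,t)$. We
obtain a member of $\calf(K,m)$, supported at the origin, whose ideal
consists of elements of weighted order at least $na$. Transport it to
the point $(1,1)$ by means of the local coordinates $x-1$ and $xy-1$
there, which thus have weights $1$ and $t$. Let $I\subset\CC[x,y]$ be the
resulting ideal.

Now set $\deg x=\gamma$ and $\deg y=\alpha$, and let $Z\in\calf(K,m)$ be
defined by the highest forms of the elements of $I$. Take a nonzero
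$f\in I$ of degree $d$, and write $f=(xy-1)^\sigma f_1$ with
$xy-1\nmid f_1$. Then $f_1(x,x^{-1})$ is a nonzero Laurent polynomial
with exponents between $-(d-\sigma a)/\alpha$ and $(d-\sigma a)/\gamma$.
It vanishes at $x=1$ to order at least $na-\sigma t$. Hence
$(d-\sigma a)a/(\alpha\gamma)\geq na-\sigma t$, that is,
\begin{equation}\label{eq:hyp}
d\geq n\alpha\gamma-\sigma\Big(\frac{\alpha\gamma}\beta-a\Big).
\end{equation}
The expression in parentheses is nonnegative, as
$\alpha,\gamma\geq2\beta$.

Let $x^iy^j$ occur in the highest form of $f$, so that
$d=\gamma i+\alpha j$. This form is divisible by $(xy)^\sigma$. We may
therefore replace $\sigma$ in \eqref{eq:hyp} by $j$ or by $i$, and we get
$$\frac{i-j}\alpha+\frac j\beta\geq n\qquad\text{and}\qquad
\frac{j-i}\gamma+\frac i\beta\geq n.$$
In the positive quadrant these inequalities define the Newton
polyhedron with vertices $(n\alpha,0)$, $(n\beta,n\beta)$ and
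$(0,n\gamma)$. The assertion follows.
\end{proof}

\section{Examples}

The examples below illustrate the two alternatives in Theorem B. Note
that the second one is excluded if $\varphi(L)\geq4\sqrt{L^2/r}$.

\begin{example}[Fibrations and scrolls]\label{exa:scroll}
If $S$ is fibered by curves $F$, then $\eps(L;r)\leq L\cdot F$. So a
fibration with $L\cdot F<\sqrt{L^2/r}$ always prevents maximality.

The factor $4$ in Theorem B cannot be lowered to $1$, however. Following
\cite{ss}, let $S\subset\PP^r$ be a smooth rational normal scroll and
$L=\calo_S(1)$. Every curve has degree at least $1>\sqrt{L^2/r}$. But
the hyperplane sections through $r$ points form a family of type $(r,1)$
with $C^2=r-1$, so $\eps(L;r)$ is not maximal. This also shows that
fibrations must be allowed in Theorem A.
\end{example}

\begin{example}[Toric surfaces]
Let $P$ be a lattice polygon and $L$ the associated line bundle on a
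smooth toric surface, so that $L^2$ is twice the area of $P$. Let
$v_\rho$ be the primitive generators of the rays, $D_\rho$ the boundary
curves, and $h(v)=-\min_P\langle\cdot,v\rangle$. If $C$ meets the torus,
the integers $C\cdot D_\rho$ are nonnegative and not all zero, and
$\sum(C\cdot D_\rho)v_\rho=0$. Since $h$ is sublinear,
$$L\cdot C=\sum(C\cdot D_\rho)\,h(v_\rho)\geq h(v)+h(-v)$$
for one of the generators $v$. So $\varphi(L)$ is at least the lattice
width of $P$.

Take for $P$ the convex hull of the lattice points in the disc of
integral radius $R$ about the origin. Then $\varphi(L)\geq2R$ and
$L^2\leq2\pi R^2$. Hence $\eps(L;r)$ is maximal for
$r\geq600+21\llog(13R^2)$, while $L^2$ grows like $R^2$ and the Picard
number is unbounded.
\end{example}

\begin{example}[Surfaces in $\PP^3$]
Let $S\subset\PP^3$ be any smooth surface of degree $d\geq5$ and
$L=\calo_S(1)$. As $K_S$ is $(d-4)$-very ample, the general member of a
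covering family of curves has gonality at least $d-2$ by
\cite[Lemma 3.2(a)]{kss}. So $\varphi(L)\geq d-2$, and
$\eps(L;r)=\sqrt{d/r}$ for $r\geq600+21\llog(2d)$. The conjectured
threshold, established in \cite[Corollary C]{bru}, is $r\geq d$.
\end{example}

\section{Applications to Seshadri constants}

We now prove Theorems B and A, and then give two further results.

Let $X\to S$ be the blow-up of $r$ very general points and $E$ the sum
of the exceptional curves. For a nef $\mathbb Q$-divisor $L$ on $S$ we have
$$\eps(L;r)=\max\{w\geq0\;|\;L-wE\text{ is nef}\}.$$
We use the basic properties of the volume of real divisor classes
\cite[Section 2.2]{PAG}. It is continuous and does not decrease when an
effective divisor is added. It satisfies $\vol(A)\geq A^2$ on the
positive cone, by Riemann--Roch, and equality holds for nef $A$.

\begin{lemma}\label{lemma:crit}
Let $L,\beta,a_1,\dots,a_s$ be as in Proposition \ref{prop:nef}. Suppose
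that $\beta a_i=K_iw^2$ for integers $K_i$ and a real number
$0<w\leq\beta/2$. Then $\eps(L;r)\geq w$ for $r=\sum K_i$.
\end{lemma}

\begin{proof}
Let $N=L-\sum D_i$ be the nef divisor on $Y$ given by Proposition
\ref{prop:nef}, and put $A=L-wE$ on $X$. Then
$$A^2=L^2-\beta\sum a_i=N^2\geq0.$$

Let $n,m$ be positive integers such that $nL$ is integral and
$m\geq nw$. Since $K_i\geq4a_i/\beta$, Proposition \ref{prop:coll} gives
a scheme $Z_i$ at each $p_i$ whose ideal pulls back into
$\calo_Y(-nD_i)$. The union $Z$ of the $Z_i$ is a flat limit of $r$
distinct fat points of multiplicity $m$ on $S$. By semicontinuity,
$$h^0(X,nL-mE)\leq h^0(S,\calo_S(nL)\otimes I_Z)\leq h^0(Y,nN).$$
So $\vol(L-w'E)\leq N^2$ for every rational $w'\geq w$, and by
continuity
\begin{equation}\label{eq:vol}
\vol(A)\leq A^2.
\end{equation}

The class $A$ lies in the closed positive cone, because $A^2\geq0$ and
$A\cdot L>0$. Suppose that $A\cdot C<0$ for an irreducible curve $C$. For
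small $\tau>0$ we then have $(A-\tau C)^2>A^2\geq0$ and
$(A-\tau C)\cdot L>0$. It follows that
$$\vol(A)\geq\vol(A-\tau C)\geq(A-\tau C)^2>A^2,$$
contradicting \eqref{eq:vol}. Thus $A$ is nef.
\end{proof}

Both theorems of the introduction follow from the next statement.

\begin{thm}\label{thm:precise}
Let $L$ be a big and nef line bundle on $S$. The conclusion of Theorem B
holds for every $r\geq600$ such that
\begin{equation}\label{eq:precise}
r\geq462+21\llog(200\,rL^2).
\end{equation}
\end{thm}

\begin{proof}
Put $H=L^2$. If $\varphi(L)<4\sqrt{H/r}$, there is a moving curve $C$
with $L\cdot C<4\sqrt{H/r}$. The index theorem gives
$0\leq C^2<16/r<1$. So $C^2=0$, and $C$ yields the required fibration.

Assume now that $\varphi(L)\geq4\sqrt{H/r}$, and put
$e=\lceil4\sqrt{rH}\rceil$. As $r\varphi(L)$ is an integer and
$rH\geq600$, we have
$$e\leq r\varphi(L)\qquad\text{and}\qquad16\,rH\leq e^2\leq16.5\,rH.$$
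Let $s=\lfloor r/21\rfloor$ and write $r=K_1+\dots+K_s$ with all
$K_i\geq21$. We apply Lemma \ref{lemma:crit} to
$$L'=24er\,L,\qquad\beta=12e^2,\qquad a_i=48K_irH,\qquad
w=24e\sqrt{rH}.$$
We check its hypotheses. First, $\beta a_i=K_iw^2$, and therefore
$\beta\sum a_i=rw^2=L'^2$. So we are in case (i) of Proposition
\ref{prop:nef}. Next,
$$\varphi(L')\geq24e^2=2\beta,\qquad w\leq6e^2=\beta/2,\qquad
a_i\geq1008\,rH\geq5\beta.$$
Finally $\beta\leq200\,rH$, so \eqref{eq:precise} gives
$s>r/21-1\geq21+\llog\beta$.

We conclude that $\eps(L';r)\geq w=\sqrt{L'^2/r}$. Hence $\eps(L';r)$ is
maximal, and so is $\eps(L;r)$.
\end{proof}

Below we use that $\llog(xy)\leq1+\max(\llog x,\llog y)$ for
$x,y\geq2$.

\begin{proof}[Proof of Theorem B]
Write $200\,rL^2=100r\cdot2L^2$. Then \eqref{eq:precise} follows from
$$r\geq483+21\llog(2L^2)\qquad\text{and}\qquad
r\geq483+21\llog(100r).$$
The first inequality holds by \eqref{eq:threshold}, and the second holds
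for all $r\geq600$.
\end{proof}

\begin{proof}[Proof of Theorem A]
At least two members of the family pass through a general point of $S$.
So $C^2>0$, and $L=\calo_S(C)$ is big and nef. Suppose that $C^2<rm^2$.
Then
$$\eps(L;r)\leq\frac{C^2}{rm}<\sqrt{\frac{C^2}r}.$$
Moreover $200\,rL^2<(8r\cdot2m)^2$, so \eqref{eq:precise} follows from
$$r\geq504+21\llog(2m)\qquad\text{and}\qquad r\geq504+21\llog(8r).$$
The first inequality holds by assumption, and the second holds for all
$r\geq600$. By Theorem \ref{thm:precise}, $S$ is fibered by curves $F$
with $C\cdot F<4\sqrt{C^2/r}<4m$.
\end{proof}

For the canonical bundle we obtain an exact multi-point counterpart of
\cite[Corollary 5.2]{kss}.

\begin{cor}
Let $S$ be a minimal surface of general type and let
$r\geq600+21\llog(2K_S^2)$. Then either $\eps(K_S;r)=\sqrt{K_S^2/r}$, or
$S$ is fibered by curves of genus $g<1+2\sqrt{K_S^2/r}$.
\end{cor}

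\begin{proof}
A general fiber $F$ has $K_S\cdot F=2g-2$. Apply Theorem B.
\end{proof}

Our last result makes no assumption on $L^2$. It should be compared with
the factor $\sqrt{1-1/r}$ in \cite[Theorem 4.1]{ss}.

\begin{prop}\label{prop:uniform}
Let $L$ be a big and nef line bundle on $S$ and let $r\geq600$. Then
either
$$\eps(L;r)\geq\sqrt{1-2^{-2^{r/21-21}}}\cdot\sqrt{L^2/r},$$
or $S$ is fibered by curves $F$ with $L\cdot F<4\sqrt{L^2/r}$.
\end{prop}

\begin{proof}
As in the proof of Theorem \ref{thm:precise}, we may assume
$\varphi(L)\geq4\sqrt{L^2/r}$, and we choose $s$ and the $K_i$ in the
same way. Put
$$\beta=\tfrac34\cdot2^{2^{s-21}},\qquad a_i=K_i\beta/4,\qquad
w=\beta/2.$$
Then $\beta$ is divisible by $12$, $s\geq21+\llog\beta$,
$a_i\geq5\beta$ and $\beta a_i=K_iw^2$. Let $\lambda>0$ be rational with
$\lambda^2L^2\geq rw^2+3$. Then $\varphi(\lambda L)\geq4w=2\beta$, so
$\lambda L$ satisfies the hypotheses of Proposition \ref{prop:nef} in
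case (ii). Lemma \ref{lemma:crit} gives $\eps(L;r)\geq w/\lambda$.
Letting $\lambda$ decrease to its infimum, we obtain
$$\eps(L;r)^2\geq\frac{rw^2}{rw^2+3}\cdot\frac{L^2}r
\geq\Big(1-\frac{12}{r\beta^2}\Big)\frac{L^2}r.$$
It remains to note that $12/(r\beta^2)\leq2^{-2^{s-20}}$ and
$s-20>r/21-21$.
\end{proof}

\end{document}
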